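\documentclass[11pt,a4paper]{article}
\usepackage{indentfirst}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf Finite time blow-up for the sinh-Gordon equation and the NLKG with rapidly growing nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that real solutions of the sinh-Gordon equation
$$
\partial_t^2u-\Delta u+\sinh u=0
$$
can blow up in finite time from smooth compactly supported data in every dimension $d\geqslant 6$. The same holds if $\sinh u$ is replaced by $ue^{u^2}$, or by any odd function that grows regularly and faster than every power. The data can be taken arbitrarily small in any super-critical Sobolev space $H^\sigma\times H^{\sigma-1}$, $\sigma<d/2$. We determine the growth rate in a backward light cone, and for $d=6$ we show that the blow-up is stable within a symmetry class. The singularity is formed by an infinite chain of almost free waves, each emitted by the previous one and focused on a smaller scale.
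\end{abstract}

\section{Introduction}

This paper concerns real classical solutions of the nonlinear Klein-Gordon equation (NLKG)
\begin{align}\label{NLKG}
\left\{
\begin{array}{l}
\partial_t^2u-\Delta u+f(u)=0,\quad (t,x)\in\R^{1+d},\\
u(0,x)=u_0(x),\ \ u_t(0,x)=u_1(x),
\end{array}
\right.
\end{align}
when $f$ grows faster than every power. The mass term is included in $f$. The main examples are $f(u)=\sinh u$, which gives the sinh-Gordon equation, and $f(u)=ue^{u^2}$. Both are defocusing, with a convex potential and a nonnegative conserved energy. Data in $C_c^\infty(\R^d)$ generate a unique smooth solution on a maximal interval $[0,T^*)$, and this solution is unbounded if $T^*<\infty$. The global regularity problem asks whether $T^*=\infty$ for all such data.

For exponential nonlinearities the large data theory is confined to $d\leqslant2$. In the plane, where $ue^{u^2}$ is critical, Ibrahim, Majdoub and Masmoudi \cite{IMM} obtained global solutions up to an energy threshold, and Struwe \cite{St} did so for all smooth data. For $d\geqslant3$ these equations are energy super-critical. Nakamura and Ozawa \cite{NO} proved global existence for data small in $H^{d/2}\times H^{d/2-1}$. Wang \cite{Wa} removed the smallness for complex data with Fourier support in the first octant, by working in spaces rougher than every Sobolev space. More is known for powers. The energy critical equation is globally well posed by the work of Grillakis \cite{Gr} and Shatah and Struwe \cite{ShSt}. In the super-critical range, Tao \cite{Ta1} constructed blow-up for specially designed defocusing systems. Following the work of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} on the Schr\"odinger equation, Shao, Wei and Zhang \cite{SWZ1} and Buckmaster and Chen \cite{BC} constructed complex blow-up solutions of the defocusing wave equation. Real solutions were found very recently. Cadiot, Ionescu and Palasek \cite{CIP} gave a computer-assisted proof for the powers $3,5,7$ in dimensions $d\geqslant9,7,6$, respectively, and Shao, Wei and Zhang \cite{SWZ2} treated all large odd powers for $d\geqslant4$. These blow-up constructions start from a self-similar or discretely self-similar solution, either of the equation itself or of a limiting Euler system. They therefore rely on a scaling symmetry, which the sinh-Gordon equation does not have.

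We show that global regularity fails for the sinh-Gordon equation, and for a large class of equations \eqref{NLKG} without scaling symmetry, in all dimensions $d\geqslant6$. To our knowledge, no blow-up of real smooth solutions was previously known for $\sinh u$ or $ue^{u^2}$ in any dimension.

\subsection{Rapidly growing nonlinearities}

Throughout, $f\in C^\infty(\R)$ is odd and $f(u)>0$ for large $u$. We call $p(u)=uf'(u)/f(u)$ the effective power of $f$, and we assume that
\begin{align}\label{F}
p(u)\to\infty,\qquad |u^kp^{(k)}(u)|\leqslant C_k\,p(u)^{1+k/2}\quad(k\geqslant1)\qquad\text{as } u\to+\infty .
\end{align}
For $\sinh u$ one has $p=u\coth u$, and for $ue^{u^2}$ one has $p=1+2u^2$. More generally, \eqref{F} holds whenever $f$ grows faster than every power and agrees for large $u$ with a logarithmico-exponential function in the sense of Hardy; see Appendix \ref{app}. An example is $\sinh(\sinh u)$.

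\subsection{Critical and super-critical spaces}

The critical Sobolev index for the power $u^p$ is $d/2-2/(p-1)$. Under \eqref{F} it is thus natural to call $H^\sigma\times H^{\sigma-1}$ \emph{super-critical} when $\sigma<d/2$. For a large amplitude $L$ put
\begin{align}\label{lambda}
\lambda(L)=\sqrt{f(L)/L},\qquad f_L(v)=f(Lv)/f(L).
\end{align}
The function $\lambda(L)$ is eventually increasing and grows faster than every power of $L$. We denote its inverse by $\mathcal L$. With $\lambda=\lambda(L)$, the function $u=\pm Lv(\lambda(t-t_0),\lambda x)$ solves \eqref{NLKG} if and only if
\begin{align}\label{scaled}
\partial_t^2v-\Delta v+f_L(v)=0 .
\end{align}

\subsection{Main results}

\begin{thm}\label{main1}
Let $d\geqslant6$ and let $f$ satisfy \eqref{F}. There exist real $\phi_0,\phi_1\in C_c^\infty(\R^d)$ and $L_0,C_0>0$ such that for every $L\geqslant L_0$ the solution of \eqref{NLKG} with
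\begin{align}\label{data}
u_0=L\phi_0(\lambda x),\qquad u_1=L\lambda\phi_1(\lambda x),\qquad\lambda=\lambda(L),
\end{align}
blows up at a time $T^*\leqslant C_0/\lambda$. In particular, for each $\sigma<d/2$ there are $C_c^\infty$ data, arbitrarily small in $H^\sigma\times H^{\sigma-1}$, that blow up in finite time.
\end{thm}

To describe the solutions, we identify $\R^6$ with $\mathbb C^3$ and set
\begin{align}\label{w}
r=|x|,\qquad w=2r^{-4}\,|x_1^2+x_2^2+x_3^2|^2-1\in[-1,1].
\end{align}
Let $\A$ be the class of functions on $\R^6$, or on a ball centered at the origin, that depend only on $(r,w)$ and are odd in $w$.

\begin{thm}\label{main2}
In the setting of Theorem \ref{main1}, there is $T\in[T^*,C_0/\lambda]$ such that \eqref{NLKG} has a smooth solution with the data \eqref{data} in the cone $\{0\leqslant t<T,\ |x|\leqslant T-t\}$, and
\begin{align}\label{rate}
\limsup_{t\uparrow T}\ \frac{\max_{|x|\leqslant T-t}|u(t,x)|}{\mathcal L\big(1/(T-t)\big)}=1 .
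\end{align}
If $d=6$, the data \eqref{data} belong to $\A$. The blow-up and \eqref{rate} then persist for all $C_c^\infty$ data in $\A$ that are close enough to \eqref{data} in $H^{400}\times H^{399}$.
\end{thm}

\begin{rem}
We add some comments on these statements.
\begin{itemize}
\item[(i)] The denominator in \eqref{rate} is asymptotic to $2\log\frac1{T-t}$ for $\sinh u$. It equals $(2\log\frac1{T-t})^{1/2}$ for $ue^{u^2}$.
\item[(ii)] By Theorem \ref{main1}, the index $d/2$ in the small data theorem of \cite{NO} cannot be lowered for the sinh-Gordon equation when $d\geqslant6$.
\item[(iii)] A nonzero real $L^2$ function cannot have its spectrum in the first octant, so our data are not covered by \cite{Wa}. The global existence results of \cite{Wa} for $\sinh u$ and $ue^{u^2}$ have no analogue for real classical solutions when $d\geqslant6$.
\item[(iv)] We do not control the solution far outside the cone, so $T^*<T$ is not excluded. The dimensions $d=3,4,5$ are not settled here; see Section \ref{further}.
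\end{itemize}
\end{rem}

\subsection{Ideas in the proof of main results}

Let $p=p(L)\gg1$. Near $v=1$ the function $f_L$ resembles $e^{p(v-1)}$, so \eqref{scaled} is practically the free wave equation as long as $|v|$ stays below $1$. Take a free wave that grows like $e^t$, and sweep space-time by the backward cones $t+|x|=\xi$. The nonlinearity is first felt on the cone where $\max|v|$ reaches $1$. Suppose that this maximum is attained on a $j$-dimensional manifold away from the vertex. The source $f_L(v)$ is then concentrated in a thin tube and grows like $e^{p\xi}$. The wave emitted by the tube runs down the cone and is amplified by a factor $p^{j/2}$ at the vertex.

The emitted wave does not disturb its source as long as it is much smaller than $1/p$ in the tube. If $j\geqslant3$, it reaches size one near the vertex while this is still true. There it is again an exponentially growing free wave, about $p$ times faster than its parent. The step can then be repeated indefinitely, with no tuning of parameters.

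Radial waves are of no use here. Their values are averages of their values on the axis, so the first contact with the level $1$ occurs at the vertex. We need a symmetry that forces $u(t,0)=0$, and all of whose orbits other than $\{0\}$ have dimension at least three. The class $\A$ has both properties. The level sets of $w$ form Cartan's isoparametric family with four principal curvatures in $S^5$ \cite{Ca,No}. Reductions by isoparametric functions are familiar for elliptic equations \cite{HP}.

The idea of a chain of waves, each forced by its predecessor and then refocused, comes from Tao \cite{Ta2}. He used it for a system whose bounded nonlinearity is built to fit the solution. Here the equation is scalar and prescribed, and the chain is driven by the leading edges of the waves.

\subsection{Notations and organization}

We write $\Box=\partial_t^2-\Delta$, $\xi=t+|x|$, $v[t]=(v(t),\partial_tv(t))$ and $S(t)=\sin(t|\nabla|)/|\nabla|$. The symbol $\nabla^a$ stands for spatial derivatives of order $a$. The constants $c,C$, and those implied by $\lesssim$ and $\sim$, depend at most on $f$ and on the number of derivatives. Dependence on another parameter is shown by a subscript.

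We use the standard local theory \cite{So}: uniqueness, finite speed of propagation, and the fact that a bounded smooth solution in a truncated backward cone can be continued. On balls in $\R^6$ of radius at least $1$ we also use, with uniform constants, the embedding $H^{k+4}\subset C^k$ and the inequalities \cite[Ch.~13]{Tay}
\begin{align}
\Big\|\prod_i\nabla^{a_i}g_i\Big\|_{L^2}&\lesssim\sum_i\|g_i\|_{H^k}\prod_{j\neq i}\|g_j\|_{L^\infty},\qquad \sum_i a_i\leqslant k,\label{moser}\\
\|\nabla^ag\|_{L^\infty}&\lesssim\|g\|_{L^\infty}^{1-a/k}\|g\|_{C^k}^{a/k},\qquad 0\leqslant a\leqslant k.\label{interp}
\end{align}

Section \ref{class} introduces the profile of the waves. Section \ref{linear} contains the linear estimates for a source concentrated in a tube. In Section \ref{nonlinear} we carry out one step of the chain and deduce the theorems. Section \ref{further} discusses the dimension, and Appendix \ref{app} verifies the properties of $f_L$. We work in $\R^6$ until Section \ref{proofs}.

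\section{The class $\A$ and the profile}\label{class}

\subsection{The class $\A$}

The group $G=\{e^{i\phi}A:\phi\in\R,\ A\in SO(3)\}$ acts isometrically on $\mathbb C^3$. Multiplying $x$ by a phase, we can make $\sum x_j^2\geqslant0$. Then $\operatorname{Re}x\perp\operatorname{Im}x$ and $|\operatorname{Re}x|\geqslant|\operatorname{Im}x|$. Hence every orbit contains a point
$$
r(\cos\vartheta,\,i\sin\vartheta,\,0),\qquad0\leqslant\vartheta\leqslant\pi/4,
$$
and there $w=\cos4\vartheta$. The $G$-invariant functions are thus the functions of $(r,w)$. In the unit sphere, the sets $\{w=\pm1\}$ are the orbits
$$
M_+=\{e^{i\phi}a:a\in S^2\},\qquad M_-=\{(a+ib)/\sqrt2:a,b\in S^2,\ a\perp b\}.
$$
Both are compact manifolds of dimension three. The angular distance from $x$ to $M_+$ is $\vartheta$, and that to $M_-$ is $\pi/4-\vartheta$. We put $M=M_+\cup M_-$.

A direct computation shows that the quartic polynomial $q=r^4w$ satisfies $\Delta q=0$ and $|\nabla q|^2=16r^6$. On $S^5$ this gives
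$$
\Delta_{S^5}\,g(w)=16\,\partial_w\big((1-w^2)\partial_wg\big).
$$
So the Legendre polynomial $P_l(w)$ is a spherical harmonic of degree $4l$. Its mean vanishes for $l\geqslant1$, which shows that $w$ is uniformly distributed in $[-1,1]$. The reflection $w\mapsto-w$ is not induced by an isometry of $\R^6$. It is nevertheless a symmetry of the equation.

\begin{lemma}\label{invariance}
Let $g$ be smooth and odd, and let $v$ be a smooth solution of $\Box v+g(v)=0$ in $\{t_0\leqslant t\leqslant t_1,\ \xi\leqslant\xi_1\}$. If both components of $v[t_0]$ lie in $\A$, then $v(t)\in\A$ for all $t$. In particular $v(t,0)=0$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the operator that averages over $G$ and then takes the odd part in $w$. On each sphere it is the orthogonal projection onto the span of the $P_l(w)$ with $l$ odd. It therefore commutes with $\Delta$ and preserves smoothness. It also does not increase the sup norm. Since $g(\Pi v)\in\A$, the function $z=v-\Pi v$ solves
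$$
\Box z=-(1-\Pi)\big(g(v)-g(\Pi v)\big)
$$
with zero data. On each time slice the right-hand side is bounded in $L^2$ by a multiple of $\|z\|_{L^2}$. The energy inequality gives $z=0$.
\end{proof}

\subsection{The profile}

Let $d\omega$ denote the $G$-invariant probability measure on $M_\pm$, and let $x\cdot\omega$ be the real scalar product. For a constant $c_\Psi>0$ put
\begin{align}\label{Psi}
\Psi(x)=c_\Psi\Big(\int_{M_+}e^{x\cdot\omega}d\omega-\int_{M_-}e^{x\cdot\omega}d\omega\Big),\qquad\psi=e^{-|x|}\Psi,\qquad\Phi=e^t\Psi=e^\xi\psi .
\end{align}
Since $\Delta\Psi=\Psi$, the function $\Phi$ is a free wave.

\begin{lemma}\label{profile}
We have $\Psi\in\A$, and $\psi(x)\to0$ as $|x|\to\infty$. There is $r_*>0$ such that $|\psi|$ attains its maximum exactly on $r_*M$. As a function of $(r,\vartheta)$, $\psi$ has a nondegenerate maximum at $(r_*,0)$.
\end{lemma}
\begin{proof}
By the Funk-Hecke formula, the kernel $e^{r\omega\cdot\omega'}$ acts on the spherical harmonics of degree $n$ on $S^5$ as multiplication by
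$$
b_n(r)=c_nr^n\int_{-1}^1e^{r\theta}(1-\theta^2)^{n+3/2}d\theta,\qquad c_n>0 .
$$
Expanding the $G$-invariant function $\Psi$ in Legendre polynomials, we obtain
$$
\Psi=2c_\Psi\sum_{l\ \mathrm{odd}}(2l+1)\,b_{4l}(r)P_l(w).
$$
Thus $\Psi\in\A$. Recall that $|P_l|\leqslant1=P_l(1)$, $P_l'(1)>0$ and $P_1(w)=w$. For $r>0$ it follows that $|\Psi(r,w)|<\Psi(r,1)$ when $|w|<1$, and that $\partial_\vartheta^2\Psi<0$ at $\vartheta=0$.

It remains to study $h(r)=\psi(re_1)$, where $e_1=(1,0,0)$. This function is positive for $r>0$ and vanishes to order four at $r=0$. A coordinate of a uniformly distributed point of $S^2$ is uniformly distributed in $[-1,1]$. From this one finds the distributions of $e_1\cdot\omega$ on $M_\pm$, and hence
$$
h(r)=c_\Psi\int_{-1}^1e^{-r(1-\theta)}m(\theta)\,d\theta,\qquad m(\theta)=\frac1\pi\operatorname{arccosh}\frac1{|\theta|}-\frac1{\sqrt2}\,\mathbf 1_{\{|\theta|<1/\sqrt2\}} .
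$$
In particular $h(r)\to0$ as $r\to\infty$. The even function $m$ decreases on $(0,1/\sqrt2)$ and is positive on $(1/\sqrt2,1)$. So $(1-\theta)m(\theta)$ changes sign at most four times.

By Laguerre's rule of signs \cite[Part V]{PS}, the number of real zeros of a Laplace transform, counted with multiplicity, is at most the number of sign changes of its density. Hence $h'$ has at most four real zeros. Three of them are at $r=0$. The maximum point $r_*$ of $h$ is therefore its only positive critical point, and $h''(r_*)<0$. The mixed derivative of $\psi$ at $(r_*,0)$ vanishes because $\psi$ is even in $\vartheta$.
\end{proof}

We fix $c_\Psi$ so that $\max|\psi|=1$. The next lemma locates the first contact of a perturbation of $\Phi$ with the levels $\pm1$. For $R\geqslant2r_*+2$ let
$$
\K_R=\{t\geqslant-R,\ \xi\leqslant1\}.
$$

\begin{lemma}\label{contact}
There are absolute constants $\rho,c_1,c_2,\varepsilon_1>0$, with $\rho\leqslant\min(1,r_*)/4$, for which the following holds. Put
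$$
\N=\{|\xi|\leqslant\rho,\ \dist(x,r_*M)\leqslant\rho\}.
$$
Let $U(t)\in\A$ for all $t$, and let $\|U-\Phi\|_{C^2(\K_R)}\leqslant\varepsilon_1$. Then there are $\xi_0,r_1$ with $|\xi_0|+|r_1-r_*|\leqslant\rho/2$ such that, with $\delta(x)=\dist(x,r_1M)$:
\begin{itemize}
\item[\rm(i)] in $\N$, $U$ has the sign of $w$, $|U|\geqslant1/2$ and $1/2\leqslant\partial_t|U|\leqslant2$;
\item[\rm(ii)] on $\N\cap\{\xi=\xi_0\}$ we have $c_2\delta^2\leqslant1-|U|\leqslant c_2^{-1}\delta^2$;
\item[\rm(iii)] $|U|\leqslant1-2c_1$ at all points of $\K_R\setminus\N$ with $\xi\leqslant\xi_0+\varepsilon_1$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $V(\xi,y)=U(\xi-|x|,x)$ for $x=(y_1,iy_2,0)$, $y\in\R^2$. This function is even in $y_2$. By Lemma \ref{profile} we can choose $\rho$ so small that, for $|\xi|\leqslant\rho$ and $|y-(r_*,0)|\leqslant\rho$, the function $e^\xi\psi$ lies in $[3/4,5/4]$ and is uniformly concave in $y$. On this set $V-e^\xi\psi=O(\varepsilon_1)$ in $C^2$. For small $\varepsilon_1$, therefore, $V$ is uniformly concave in $y$, and $V,\partial_\xi V\in[1/2,2]$.

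For each $\xi$, the function $V(\xi,\cdot)$ has a unique maximum in the disc, at distance $O(\varepsilon_1)$ from the center. By evenness it lies on $y_2=0$. The maximum value is continuous in $\xi$ and equals $e^\xi+O(\varepsilon_1)$. So it equals $1$ for some $\xi_0=O(\varepsilon_1)$, and is then attained at a point $(r_1,0)$. In the disc, $\delta=|y-(r_1,0)|$. This gives (i) and (ii) near $r_*M_+$, and they follow near $r_*M_-$ by oddness in $w$.

Finally, Lemma \ref{profile} gives $c_1>0$ such that $e^{\min(\xi,0)}|\psi|\leqslant1-4c_1$ if $\xi<-\rho$ or $\dist(x,r_*M)>\rho$. Then (iii) holds once $\varepsilon_1\ll c_1$.
\end{proof}

\section{Estimates for the wave emitted by a tube}\label{linear}

In this section $r_*/2\leqslant r_1\leqslant2r_*$ and $\delta(x)=\dist(x,r_1M)$. Let $\G_\kappa$ be the Green function of $\kappa^2-\Delta$ on $\R^6$. In terms of the modified Bessel function $K_2$,
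\begin{align}\label{green}
\G_\kappa(x)=\frac{\kappa^2K_2(\kappa|x|)}{(2\pi)^3|x|^2}=c\,\kappa^{3/2}|x|^{-5/2}e^{-\kappa|x|}\Big(1+O\Big(\frac1{\kappa|x|}\Big)\Big)\quad\text{for }\kappa|x|\gtrsim1 .
\end{align}
Let $\mathcal M_tg(x)$ be the average of $g(x+ty)$ over $(y,y_7)\in S^6\subset\R^6\times\R$. Kirchhoff's formula in $\R^7$ and the method of descent give $S(t)g=\frac1{15}(t^{-1}\partial_t)^2(t^5\mathcal M_tg)$. Consequently
\begin{align}\label{kirch}
|S(t)g|\lesssim\sum_{a=0}^2t^{a+1}\mathcal M_t|\nabla^ag|,\qquad t>0 .
\end{align}

\subsection{Upper bound}

For $\kappa\geqslant1$ and $|\xi_1|\leqslant1$ define
\begin{align}\label{W}
W(t,x)=\exp\big(\kappa(\xi-\xi_1)-\kappa\delta(x)^2\big).
\end{align}

\begin{lemma}\label{tube}
Suppose that $|\nabla^aF|\leqslant\kappa^a(W+\kappa^{-4})$ for $a\leqslant2$ in the set $\{-R\leqslant t\leqslant t_1,\ \xi\leqslant\xi_1\}$. Then in this set
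$$
\Big|\int_{-R}^tS(t-t')F(t')\,dt'\Big|\leqslant Ce^{\kappa(\xi-\xi_1)}(1+\kappa|x|)^{-3/2}+C_R\kappa^{-2},
$$
where $C$ does not depend on $R$.
\end{lemma}
\begin{proof}
Where $\delta>r_1/2$ we have $W\lesssim\kappa^{-4}$. By \eqref{kirch}, the terms of size $\kappa^{a-4}$ contribute at most $C_R\kappa^{-2}$. Put $g=e^{-\kappa\delta^2}\mathbf 1_{\{\delta\leqslant r_1/2\}}$ and $Y=(y,y_7)$. The remaining contribution is bounded by a constant times
$$
e^{\kappa(t-\xi_1)}\int_{\R^7}|Y|^{-5}(1+\kappa|Y|)^2e^{-\kappa|Y|}\,e^{\kappa|x+y|}g(x+y)\,dY .
$$
The kernel here is comparable to the Green function of $\kappa^2-\Delta$ on $\R^7$, whose integral in $y_7$ is $\G_\kappa(y)$. It is therefore enough to prove that
\begin{align}\label{J}
J(x):=\int_{\R^6}\G_\kappa(x-y)e^{\kappa(|y|-|x|)}g(y)\,dy\lesssim(1+\kappa|x|)^{-3/2}.
\end{align}

{\it Case 1.} Let $r=|x|\geqslant r_1/4$. We bound $g$ by the radial function $e^{-\kappa(|y|-r_1)^2}$ restricted to $\big||y|-r_1\big|\leqslant r_1/2$. On radial functions, $(\kappa^2-\Delta)^{-1}$ has the kernel
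$$
(rr')^{-2}I_2(\kappa\min(r,r'))K_2(\kappa\max(r,r'))\,r'^5\lesssim\kappa^{-1}(r'/r)^{5/2}e^{-\kappa|r-r'|}
$$
with respect to $dr'$, where $I_2$ is the other modified Bessel function. Hence $J\lesssim\kappa^{-3/2}r^{-5/2}$, which implies \eqref{J}.

{\it Case 2.} Let $|x|\leqslant r_1/4$, and write $x=|x|\omega$, $y=|y|\omega'$. Since $|x-y|\geqslant|y|-x\cdot\omega'$, we get from \eqref{green} that
$$
J(x)\lesssim\kappa^{3/2}\int e^{-\kappa|x|\,|\omega-\omega'|^2/2}g(y)\,dy .
$$
The set $r_1M$ is a compact submanifold of dimension three and codimension three, contained in a sphere. Therefore, for $\ell,\beta>0$,
$$
\big|\{y:\delta(y)\leqslant\min(\ell,r_1/2),\ |\omega'-\omega|\leqslant\beta\}\big|\lesssim\ell^3(\beta+\ell)^3 .
$$
Summing over $\ell=2^i\kappa^{-1/2}$, $i\geqslant0$, we see that the measure $\kappa^{3/2}g\,dy$ gives mass $O(\beta^3)$ to $\{|\omega'-\omega|\leqslant\beta\}$ whenever $\beta\gtrsim\kappa^{-1/2}$. Summing over $\beta=2^i(1+\kappa|x|)^{-1/2}$, $i\geqslant0$, proves \eqref{J}.
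\end{proof}

\subsection{Asymptotics near the origin}

\begin{lemma}\label{focus}
There is an absolute constant $c_*>0$ with the following property. Let $B\geqslant1$. Let $\gamma\in\A$ be continuous and supported in $\{r_*/2\leqslant|x|\leqslant2r_*\}$, with $|\gamma|\leqslant B(e^{-N\delta^2/B}+N^{-2})$. Put
\begin{align}\label{alpha}
\alpha=c_*N^{3/2}\int_{\{w>0\}}|y|^{-5/2}\gamma(y)\,dy .
\end{align}
Then, as $N\to\infty$,
$$
\big(\G_N*(e^{N|\cdot|}\gamma)\big)(x/N)-\alpha\Psi(x)\to0\quad\text{in }C^\infty_{\rm loc}(\R^6),
$$
uniformly in $\gamma$ and $r_1$.
\end{lemma}
\begin{proof}
For bounded $x$ and $|y|\sim1$, \eqref{green} gives
$$
\G_N(x/N-y)e^{N|y|}=cN^{3/2}|y|^{-5/2}\big(e^{x\cdot y/|y|}+O(N^{-1})\big).
$$
The measure $d\mu=cN^{3/2}|y|^{-5/2}\gamma\,dy$ has bounded total variation, and its variation on $\{\delta\geqslant N^{-1/4}\}$ tends to zero. Since $\mu$ is $G$-invariant, we may replace $e^{x\cdot y/|y|}$ by its average over the orbit of $y$. As $y$ approaches $r_1M_\pm$, this average tends to $\int_{M_\pm}e^{x\cdot\omega}d\omega$. Moreover $\mu(w<0)=-\mu(w>0)$, because $\gamma\in\A$ and $w$ is uniformly distributed. This proves locally uniform convergence, with $c_*=c/c_\Psi$. Both functions solve $\Delta g=g$ for $|x|<Nr_*/2$, so interior elliptic estimates give convergence of all derivatives.
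\end{proof}

\section{Blow-up for NLKG}\label{nonlinear}

\subsection{Estimates for $f_L$}

From now on $p$ denotes the number $p(L)$. The next lemma, proved in Appendix \ref{app}, contains all that we use about $f$.

\begin{lemma}\label{fL}
There is $c_0>0$ such that the following hold for all $k\geqslant0$ and $B\geqslant1$, as $L\to\infty$.
\begin{itemize}
\item[\rm(i)] $|f_L^{(k)}(v)|\leqslant C_{k,B}\,p^k\big(e^{p(|v|-1)/2}+e^{-c_0\sqrt p}\big)$ for $|v|\leqslant1+B/p$.
\item[\rm(ii)] $f_L(1+y/p)\to e^y$ uniformly for $|y|\leqslant B$.
\item[\rm(iii)] If $\lambda(L')=N\lambda(L)$ with $1/B\leqslant N\leqslant Bp$, then $L'/L\to1$ and $p(L')/p\to1$, uniformly in $N$.
\end{itemize}
\end{lemma}

\subsection{One step of the chain}

Put $s=400$ and $\mathcal H^k=(H^k\times H^{k-1})(\{|x|<R+1\})$. Given $R$ and $\varepsilon$, we call the data $v[-R]$ \emph{$L$-admissible} if both components are smooth on $\{|x|\leqslant R+1\}$, belong to $\A$, and satisfy
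\begin{align}\label{adm}
\|v[-R]-\Phi[-R]\|_{\mathcal H^6}\leqslant\varepsilon,\qquad\|v[-R]\|_{\mathcal H^s}\leqslant p(L)^4 .
\end{align}

\begin{prop}\label{step}
There exist $R,\varepsilon,L_0$ such that for $L\geqslant L_0$ and any $L$-admissible data there are $N\in[p/2,2p]$ and $|\tau|\leqslant1/2$ with the following properties.
\begin{itemize}
\item[\rm(i)] Equation \eqref{scaled} has a smooth solution with these data in
$$
\Omega=\{-R\leqslant t\leqslant\tau-R/N,\ \xi\leqslant\tau+1/N\},
$$
and $|v|\leqslant1+C/p$ there. For each $\xi'$ with $|\xi'-\tau|\leqslant1/N$, there is a point of $\Omega\cap\{\xi=\xi'\}$ at which $v\geqslant1-C/p$.
\item[\rm(ii)] Let $\lambda(L')=N\lambda(L)$ and $v'(t,x)=-(L/L')\,v(\tau+t/N,x/N)$. Then $v'[-R]$ is $L'$-admissible.
\end{itemize}
\end{prop}

\begin{proof}
We choose $R\geqslant2r_*+2$ first, then $\varepsilon$, and then $L_0$. The value of $R$ is fixed in Step 4 in terms of constants that depend only on $f$. The symbol $o(1)$ refers to $L\to\infty$ with $R$ fixed, and is uniform over all admissible data.

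\medskip
{\it Step 1. The free part.} Let $U$ be the free wave in $\K_R$ with $U[-R]=v[-R]$. By Lemma \ref{invariance}, $U(t)\in\A$. Extend $v[-R]-\Phi[-R]$ to $\R^6$ by an operator that is bounded on all Sobolev spaces. This extends $U-\Phi$ to a free wave whose norm, for $-R\leqslant t\leqslant1$, is at most $C_R\varepsilon$ in $H^6\times H^5$ and at most $C_Rp^4$ in $H^s\times H^{s-1}$. By Sobolev's inequality we can choose $\varepsilon=\varepsilon(R)\leqslant1$ so that $\|U-\Phi\|_{C^2(\K_R)}\leqslant\varepsilon_1$. Interpolating between the two Sobolev bounds and using $\Box U=0$, we also get
\begin{align}\label{Uder}
|\nabla_{t,x}^aU|\leqslant C_R\,p^{1/8}\quad\text{in }\K_R,\qquad a\leqslant10 .
\end{align}
Let $\xi_0$, $r_1$ and $\delta$ be given by Lemma \ref{contact}.

\medskip
{\it Step 2. Choice of $N$ and $\tau$.} Put
$$
N=p\,\partial_tU(\xi_0-r_1,r_1e_1)\in[p/2,2p],\qquad\kappa=p\min(1/8,c_2/4).
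$$
Fix a smooth $\chi_0$ with values in $[0,1]$, supported in $(r_*/2,2r_*)$ and equal to $1$ on $[r_*-\rho,r_*+\rho]$. Define
$$
\gamma(x)=\chi_0(|x|)\,f_L\big(U(\xi_0-|x|,x)\big)\in\A .
$$
Lemma \ref{contact}, Lemma \ref{fL}(i) and \eqref{Uder} give, for large $L$,
\begin{align}\label{gamma}
|\nabla^a\gamma|\lesssim p^a\big(e^{-2\kappa\delta^2}+p^{-5}\big),\qquad a\leqslant10 .
\end{align}
By Lemma \ref{contact}(ii) and Lemma \ref{fL}(ii), $\gamma\gtrsim1$ within distance $p^{-1/2}$ of $r_1M_+$. This region has volume $\sim p^{-3/2}$. By Lemma \ref{contact}(i), (iii) and Lemma \ref{fL}(i), $\gamma\geqslant-p^{-5}$ everywhere in $\{w>0\}$. Hence the number $\alpha$ in \eqref{alpha} satisfies $\alpha\sim1$. We set
$$
\tau=\xi_0-N^{-1}\log\alpha,\qquad\xi_1=\tau+1/N .
$$
Then $|\xi_1-\xi_0|\lesssim1/p$, and $|\tau|\leqslant1/2$ for large $L$. Define $W$ by \eqref{W}, so that $W\leqslant1$ in $\Omega$. By Lemma \ref{contact},
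\begin{align}\label{Ubound}
\begin{split}
|U|&\leqslant1+C/p+(\xi-\xi_1)/2-c_2\delta^2\quad\text{in }\Omega\cap\N,\\
|U|&\leqslant1-2c_1\quad\text{in }\Omega\setminus\N .
\end{split}
\end{align}

Write $v=U+D$ and $F=f_L(v)$, so that $\Box D=-F$ and $D[-R]=0$. We use a continuity argument in $t_1$. Assume that a smooth solution exists in $\Omega'=\Omega\cap\{t\leqslant t_1\}$ and satisfies
\begin{align}\label{boot}
|D|\leqslant c_1\ \text{ in }\Omega',\qquad|D|\leqslant p^{-5/4}\ \text{ in }\Omega'\cap\{|x|\geqslant r_*/4\}.
\end{align}
Then $|v|\leqslant1+C/p$ in $\Omega'$. From \eqref{Ubound}, Lemma \ref{fL}(i) and the choice of $\kappa$ we obtain, for $k\leqslant s$,
\begin{align}\label{coef}
p^{-k}|f_L^{(k)}(v)|\lesssim W^2\mathbf 1_{\N}+e^{-c_0\sqrt p}\quad\text{in }\Omega' .
\end{align}

\medskip
{\it Step 3. Energy estimate.} Let $B_t=\{|x|\leqslant\xi_1-t\}$ be the slice of $\Omega$ at time $t$, and put
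$$
\|g\|_k=\sum_{a\leqslant k}p^{-a}\|\nabla^ag\|_{L^2(B_t)},\qquad E(t)=\|D\|_s+p^{-1}\|\partial_tD\|_{s-1}.
$$
In the variable $y=px$, the ball $B_t$ has radius at least $1$, and $p^3\|\cdot\|_k$ is equivalent to the $H^k$ norm. Step 1 gives
\begin{align}\label{Unorm}
\|U\|_s+\|\nabla_{t,x}U\|_{s-1}\leqslant C_R ,
\end{align}
by the low norm for derivatives of order at most $6$ and by the high norm for the others.

For $a\geqslant1$, $p^{-a}\nabla^aF$ is a sum of terms
\begin{align}\label{faa}
p^{-k}f_L^{(k)}(v)\prod_{i=1}^kp^{1-a_i}\nabla^{a_i}v,\qquad a_i\geqslant1,\quad\sum_ia_i=a .
\end{align}
Each factor of the product equals $\nabla_y^{a_i-1}(\nabla U)+\nabla_y^{a_i}(pD)$. Let $\chi(x)$ be a fixed smooth function with values in $[0,1]$, vanishing for $|x|\leqslant r_*/4$ and equal to $1$ for $|x|\geqslant r_*/2$. On $\N$ we may replace $pD$ by $p\chi D$, which is bounded by $1$ according to \eqref{boot}. Outside $\N$ we use $|pD|\leqslant p$, and the factor $e^{-c_0\sqrt p}$ in \eqref{coef} absorbs the resulting powers of $p$. In both cases we apply \eqref{moser} in the variable $y$. Together with \eqref{Unorm}, this yields
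$$
\|F\|_{s-1}\leqslant C_R\big(1+p\|D\|_{s-1}\big).
$$
The energy inequality in the cone, and the bound $\|D\|_{L^2(B_t)}\leqslant C_R$ from \eqref{boot}, now give
$$
E(t)\leqslant C_R+Cp^{-1}\int_{-R}^t\|F\|_{s-1}\,dt'\leqslant C_R+C_R\int_{-R}^tE\,dt' .
$$
By Gronwall's lemma,
\begin{align}\label{energy}
E(t)\leqslant C_R .
\end{align}
Sobolev's inequality in the variable $y$ then gives $|\nabla^aD|\leqslant C_Rp^{a+3}$ for $a\leqslant396$. Thus $p\chi D$ is bounded by $p^{-1/4}$, and its $C^{396}_y$ norm is at most $C_Rp^4$. By \eqref{interp},
\begin{align}\label{Dder}
p^{1-a}|\nabla^a(\chi D)|\leqslant C_R\,p^{-\frac14+\frac{17}{4}\cdot\frac a{396}}\leqslant C_R\,p^{-1/8},\qquad a\leqslant10 .
\end{align}

\medskip
{\it Step 4. Pointwise estimate.} Let $a\leqslant10$. On $\N$ we have $|\nabla U|\lesssim1$. By \eqref{Uder} and \eqref{Dder}, the other parts of the factors in \eqref{faa} are $o(1)$ there. Outside $\N$ all these factors are bounded by $C_Rp^4$. So \eqref{coef} gives, for $L\geqslant L_0(R)$,
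\begin{align}\label{source}
|\nabla^aF|\leqslant Cp^a\big(W^2+p^{-5}\big)\quad\text{in }\Omega',\qquad a\leqslant10,
\end{align}
with $C$ independent of $R$. Since $\kappa\sim p$ and $W\leqslant1$, Lemma \ref{tube} shows that
\begin{align}\label{Dbound}
|D|\leqslant Ce^{\kappa(\xi-\xi_1)}(1+\kappa|x|)^{-3/2}+C_Rp^{-2}\quad\text{in }\Omega' .
\end{align}
For $|x|\geqslant r_*/4$ the right-hand side is at most $C_Rp^{-3/2}$, hence at most $\frac12p^{-5/4}$ for large $L$. Everywhere in $\Omega$ we have
$$
(\xi_1-\xi)+|x|=\xi_1-t\geqslant R/N .
$$
So the first term in \eqref{Dbound} is at most $C'R^{-3/2}$, with $C'$ independent of $R$. We now fix $R$ so that $C'R^{-3/2}\leqslant c_1/4$. For large $L$, both bounds in \eqref{boot} are then improved by a factor $2$.

By continuity and the continuation criterion, the solution exists in all of $\Omega$, and the estimates above hold there. By Lemma \ref{invariance}, $v(t)\in\A$. If $|\xi'-\tau|\leqslant1/N$, the point $(\xi'-r_1,r_1e_1)$ lies in $\Omega\cap\N$. There $U\geqslant1-C/p$ by Lemma \ref{contact}, and $|D|\leqslant p^{-5/4}$. This proves (i).

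\medskip
{\it Step 5. Leading order of the source.} Put
$$
F_0=e^{N(\xi-\xi_0)}\gamma(x),\qquad D_0=e^{N(t-\xi_0)}\,\G_N*(e^{N|\cdot|}\gamma)=\int_{-\infty}^tS(t-t')F_0(t')\,dt' .
$$
The last equality is the identity $\int_0^\infty e^{-Nt}S(t)\,dt=(N^2-\Delta)^{-1}$. By \eqref{gamma} and $N\geqslant2\kappa$, the function $F_0$ also satisfies \eqref{source} in $\Omega$. We claim that
\begin{align}\label{diff}
|\nabla^a(F-F_0)|\leqslant o(1)\,\kappa^a(W+\kappa^{-4})\quad\text{in }\Om%ega,\qquad a\leqslant9 .
\end{align}

Fix $\eta>0$. Where $W\leqslant\eta$, \eqref{source} gives $|F-F_0|\lesssim\eta W+p^{-5}$. Where $W\geqslant\eta$, we have $|\xi-\xi_0|\leqslant C_\eta/p$ and $\delta\leqslant C_\eta p^{-1/2}$. Suppose that $x$ is near $r_1M_+$; the other case follows by oddness. Since $U$ is $G$-invariant and bounded in $C^2$, the definition of $N$ and \eqref{boot} give
$$
p\,v(t,x)=p\,U(\xi_0-|x|,x)+N(\xi-\xi_0)+o(1).
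$$
Moreover $U(\xi_0-|x|,x)=1+O_\eta(1/p)$. Hence $F-F_0=o(1)$ on $\{W\geqslant\eta\}$ by Lemma \ref{fL}(ii). Since $\eta$ is arbitrary, \eqref{diff} holds for $a=0$.

On a ball of radius $1/p$ inside $B_t$, the weight $W+\kappa^{-4}$ varies by at most a factor $C_R$. Such balls cover $B_t$. Applying \eqref{interp} in the variable $y$ on each of them, with the bounds \eqref{source} for $F$ and $F_0$, we obtain \eqref{diff} for all $a\leqslant9$.

\medskip
{\it Step 6. The new data.} The function $Z=D+D_0$ is given by
$$
Z=\int_{-R}^tS(t-t')(F_0-F)\,dt'+\int_{-\infty}^{-R}S(t-t')F_0\,dt' .
$$
For $t'\leqslant-R$ we have $|\nabla^aF_0(t')|\lesssim p^ae^{N(t'+R-1)}$, because $R\geqslant2r_*+2$. By \eqref{kirch}, the second integral and its spatial derivatives up to order $7$ are exponentially small in $p$. To the derivatives of the first integral we apply Lemma \ref{tube} and \eqref{diff}. The result is
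$$
|\nabla^kZ|\leqslant o(1)\,p^k\quad\text{in }\Omega,\qquad k\leqslant7 .
$$
The equation $\partial_t^2Z=\Delta Z+F_0-F$ gives $|\nabla^k\partial_t^2Z|\leqslant o(1)p^{k+2}$ for $k\leqslant5$. Taylor's formula on the time interval $[\tau-(R+1)/N,\tau-R/N]$ then gives $|\nabla^k\partial_tZ|\leqslant o(1)p^{k+1}$ on the top slice of $\Omega$, for $k\leqslant5$.

Write $\tilde g(t,x)=g(\tau+t/N,x/N)$. The top slice of $\Omega$ becomes $\{t=-R,\ |x|\leqslant R+1\}$, and we have just shown that $\tilde Z[-R]=o(1)$ in $\mathcal H^6$. Since $U(t,0)=0$, \eqref{Uder} shows that $\tilde U[-R]=o(1)$ in $\mathcal H^6$ as well. Finally $\alpha e^{N(\tau-\xi_0)}=1$. So Lemma \ref{focus}, which applies by \eqref{gamma}, gives $\tilde D_0[-R]=\Phi[-R]+o(1)$ in $\mathcal H^6$. As $v=U+Z-D_0$, and $L/L'\to1$ by Lemma \ref{fL}(iii), we conclude that
$$
\|v'[-R]-\Phi[-R]\|_{\mathcal H^6}=o(1).
$$
For the high norm, \eqref{Unorm} and \eqref{energy} give $\|v'[-R]\|_{\mathcal H^s}\leqslant C_Rp^3$. By Lemma \ref{fL}(iii), this is less than $p(L')^4$ for large $L$. Thus $v'[-R]$ is $L'$-admissible, and (ii) is proved.
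\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}\label{proofs}

{\it Step 1.} Let $d=6$. Take $R,\varepsilon,L_0$ from Proposition \ref{step}, and enlarge $L_0$ so that $p(L)\geqslant4$ for $L\geqslant L_0$. Let $\zeta\in C_c^\infty(\R^6)$ be radial and equal to $1$ for $|x|\leqslant R+1$. Put $(\phi_0,\phi_1)=\zeta\,\Phi[-R]$. For $L\geqslant L_0$, with $L_0$ enlarged again if necessary, these data are $L$-admissible. So are all smooth data in $\A$ that are close to them in $H^s\times H^{s-1}$. We start from any such data and pass to \eqref{NLKG} by the scaling \eqref{lambda}.

Set $L_1=L$, $\lambda_1=\lambda(L)$ and $\tau_1=R/\lambda_1$. We apply Proposition \ref{step} repeatedly. If the $n$-th application gives the numbers $N_n$ and $\tau^{(n)}$, we put
$$
\lambda_{n+1}=N_n\lambda_n,\qquad L_{n+1}=\mathcal L(\lambda_{n+1}),\qquad\tau_{n+1}=\tau_n+\tau^{(n)}/\lambda_n .
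$$
Then $\lambda_{n+1}\geqslant2\lambda_n$, so that $L_n$ increases to infinity. The times $\tau_n$ converge to a limit $T$, and
\begin{align}\label{T}
|T-\tau_n|\leqslant\sum_{k\geqslant n}\frac1{2\lambda_k}\leqslant\frac1{\lambda_n}.
\end{align}
In particular $T\leqslant(R+1)/\lambda_1$. Put $t_n=\tau_n-R/\lambda_n$, so that $t_1=0$ and $t_n\uparrow T$. If $v_n$ is the $n$-th solution, then
$$
u(t,x)=(-1)^{n-1}L_n\,v_n\big(\lambda_n(t-\tau_n),\lambda_nx\big)
$$
solves \eqref{NLKG} in
$$
\Omega_n=\{t_n\leqslant t\leqslant t_{n+1},\ t+|x|\leqslant\tau_{n+1}+1/\lambda_{n+1}\}.
$$
By Proposition \ref{step}(ii), consecutive pieces have the same Cauchy data on their common slice. They therefore form one smooth solution. By \eqref{T}, its domain contains the cone $\{0\leqslant t<T,\ |x|\leqslant T-t\}$.

Proposition \ref{step}(i) and \eqref{T} show that, as $n\to\infty$,
$$
\max\{|u(t,x)|:t_n\leqslant t\leqslant t_{n+1},\ |x|\leqslant T-t\}=(1+o(1))L_n .
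$$
For $t_n\leqslant t\leqslant t_{n+1}$ we have $(R-1)/\lambda_{n+1}\leqslant T-t\leqslant(R+1)/\lambda_n$. Hence $\mathcal L(1/(T-t))=(1+o(1))L_n$ by Lemma \ref{fL}(iii). This proves \eqref{rate}. By finite speed of propagation, the maximal solution on $\R^6$ coincides with $u$ in the cone for as long as it exists. Since $u$ is unbounded, $T^*\leqslant T$.

\medskip
{\it Step 2.} Let $d>6$, and write the points of $\R^d$ as $(x,x')\in\R^6\times\R^{d-6}$. Take $(\phi_0,\phi_1)=\zeta(x,x')\,\Phi[-R](x)$, where $\zeta\in C_c^\infty(\R^d)$ equals $1$ on the ball of radius $R+1$. The solution of Step 1, regarded as independent of $x'$, has the data \eqref{data} on the base of the cone $|(x,x')|\leqslant T-t$. Its maximum over each slice of the cone is the same as before. So \eqref{rate} and $T^*\leqslant T$ follow as in Step 1.

\medskip
{\it Step 3.} For $1\leqslant\sigma<d/2$, the data \eqref{data} satisfy
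$$
\|(u_0,u_1)\|_{H^\sigma\times H^{\sigma-1}}\leqslant C_{\sigma,d}\,L\,\lambda(L)^{\sigma-d/2}.
$$
This tends to zero as $L\to\infty$, because $\lambda(L)$ grows faster than every power of $L$. Smaller values of $\sigma$ follow by embedding. $\hfill\Box$

\section{Further discussions on the dimension}\label{further}

The remarks in this section are heuristic. The dimension enters the proof through the exponent $3/2$ in Lemma \ref{tube}, which is half the dimension of $M$. For a contact set of dimension $j$, an emitted wave of size one at the vertex has size $p^{-j/2}$ in the tube. There it changes the source by the factor $\exp(O(p^{1-j/2}))$, so our perturbative argument needs $j\geqslant3$.

If $d\leqslant5$, every non-transitive closed subgroup of $O(d)$ has an orbit of dimension at most two in the unit sphere, and a contact on such an orbit is too weak. For $j=2$ the source and the emitted wave interact at leading order, through Liouville's equation. The result of \cite{SWZ2} for large powers suggests that the sinh-Gordon equation also blows up for $d=4,5$. A proof would have to follow this strongly nonlinear interaction. We make no prediction for $d=3$.

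\appendix
\section{Proof of Lemma \ref{fL}}\label{app}

By \eqref{F}, the function $p(u)^{-1/2}$ is Lipschitz in $\log u$ for large $u$. Hence there is $c>0$ such that
\begin{align}\label{slow}
3p/4\leqslant p(Lv)\leqslant2p\qquad\text{for }|v-1|\leqslant cp^{-1/2},
\end{align}
and $p(Lv)/p\to1$ if $|v-1|=o(p^{-1/2})$. Together with
\begin{align}\label{logf}
\log f_L(v)=\int_1^vp(L\theta)\,\frac{d\theta}\theta ,
\end{align}
this proves (ii). Since $d\log\lambda/d\log u=(p(u)-1)/2$, it also gives $|\log(L'/L)|\leqslant C_B\,p^{-1}\log p$ in (iii), and (iii) follows.

From $(\log f)'=p(u)/u$ and \eqref{F} we get $|(\log f)^{(k)}|\lesssim(p(u)/u)^k$ for $k\geqslant1$. Therefore
$$
|f^{(k)}(u)|\lesssim g_k(u):=\big(p(u)/u\big)^kf(u)\qquad\text{for large }u .
$$
Put $v_1=1-cp^{-1/2}$. For $v_1\leqslant v\leqslant1+B/p$, this bound, \eqref{slow} and \eqref{logf} give
$$
|f_L^{(k)}(v)|\lesssim p^kf_L(v)\leqslant C_B\,p^ke^{p(v-1)/2}.
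$$
Next, $ug_k'/g_k=p(u)+O_k(p(u)^{1/2})$, so $g_k$ eventually increases to infinity. For $0\leqslant v\leqslant v_1$ and large $L$ it follows that
$$
|f_L^{(k)}(v)|\lesssim L^kg_k(Lv_1)/f(L)\lesssim p^kf_L(v_1)\leqslant p^ke^{-c\sqrt p/2}.
$$
Negative $v$ are covered by oddness. This proves (i). $\hfill\Box$

\medskip
Finally we justify the claim made after \eqref{F}. Logarithmico-exponential functions are closed under differentiation, and each of them has a limit in $[-\infty,\infty]$ at infinity \cite{Ha}. If such a function $g$ has a finite limit, then $ug'\to0$. If $|g|\to\infty$, we apply this to $|g|^{-\epsilon}$. In both cases $|ug'|\leqslant(1+|g|)^{1+\epsilon}$ for large $u$, for any $\epsilon>0$. If $f$ grows faster than every power, the limit of $p(u)$ must be $+\infty$. Applying the last inequality successively to $(u\partial_u)^jp$, $j<k$, with small $\epsilon$, we obtain \eqref{F}.

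\end{document}
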